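\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{definitions}[theorem]{\sc Definitions}
\newtheorem{example}[theorem]{\sc Example}
\newtheorem{claim}[theorem]{}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fI}{\mathfrak I}
\newcommand{\hI}{\widehat{\mathfrak I}}
\newcommand{\hU}{\widehat U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GK}{\operatorname{GKdim}}

\begin{document}
\title[Pointed Hopf algebras and Poisson groups]{Pointed Hopf algebras away from roots of unity and Poisson algebraic groups}
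\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 16T05; Secondary 17B62, 16P90, 18M15}

\begin{abstract}
We study complex pointed Hopf algebras whose group-like elements form a finitely generated abelian group, acting locally finitely by conjugation with eigenvalues in a torsion-free group $\exp(2\pi i\Lambda)$. We prove that their category is equivalent to a category of commutative Poisson Hopf algebras. No formal parameter occurs, and we assume neither that the braiding is diagonal nor that the algebra is graded or generated in degree one. The equivalence preserves the underlying vector space, the coradical filtration and the Gelfand--Kirillov dimension. The Hopf algebras of finite Gelfand--Kirillov dimension in this class are thus classified by Poisson structures on solvable algebraic groups. In particular, connected Hopf algebras of finite Gelfand--Kirillov dimension correspond to finite-dimensional Lie bialgebras whose Lie algebra is nilpotent. The proof applies the Riemann--Hilbert correspondence to the braid group representations attached to a Hopf algebra.
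\end{abstract}
\maketitle

\section*{Introduction}

Every Hopf algebra is a commutative algebra in the braided category of its own Yetter--Drinfeld modules. The braid groups therefore act on its tensor powers. In this paper we use these representations to determine the Hopf algebra itself.

Our motivation is the structure theory of Hopf algebras $A$ whose coradical is a Hopf subalgebra. We first list the results that are closest to ours.\smallskip

$\bullet$ The lifting method \cite{AS1} describes $A$ in stages. One determines a Nichols algebra, then the graded Hopf algebra $\gr A$, and finally all the deformations of $\gr A$. For finite-dimensional pointed Hopf algebras with abelian group, the last stage is carried out in \cite{AG}.\smallskip

$\bullet$ Ardizzoni, Menini and \c{S}tefan \cite{AMS} describe $A$ as a bosonization twisted by a cocycle, when the coradical is semisimple or satisfies certain splitting conditions. They suggest that monoidal methods may give direct information on $A$, without passing through $\gr A$. For infinite groups their splitting conditions may fail, see Example \ref{ex:Jordan}.\smallskip

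$\bullet$ Pointed domains of finite Gelfand--Kirillov dimension with abelian group are classified in \cite{AS2}, \cite{AA} when the infinitesimal braiding is diagonal and no diagonal entry is a root of unity. When the entry $1$ is allowed, generation in degree one fails and Jordan blocks appear. Nichols algebras with such blocks are studied in \cite{AAH}, and pre-Nichols algebras in \cite{ASa}.\smallskip

$\bullet$ Connected Hopf algebras are classified up to Gelfand--Kirillov dimension four in \cite{Zh}, \cite{WZZ}. In general they need not be enveloping algebras, even as algebras \cite{BGZ}.\smallskip

$\bullet$ Over $\C[[\hbar]]$, Lie bialgebras can be quantized and dequantized \cite{EK}. Pulmann and \v{S}evera \cite{PS} obtain the formal quantization of Poisson Hopf algebras from a description of Hopf algebras by their nerves.\smallskip

$\bullet$ For numerical values of the parameter, the Knizhnik--Zamolodchikov equation relates Lie algebras of Kac--Moody type to their quantum groups \cite{KL}, \cite{Va}. A related description of graded bialgebras by perverse sheaves is given in \cite{KS}.\medskip

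Our aim is to replace all the stages of the lifting method by one equivalence of categories, valid away from roots of unity. Fix an additive subgroup $\Lambda\subseteq\C$ with $\Lambda\cap\Z=0$. Then $\lambda\mapsto e^{2\pi i\lambda}$ maps $\Lambda$ isomorphically onto a torsion-free group $\Theta\subseteq\C^\times$. Every finitely generated torsion-free subgroup of $\C^\times$ arises in this way. We consider two categories.

The objects of $\cH_\Lambda$ are the pointed Hopf algebras $A$ such that $\Gamma=G(A)$ is finitely generated abelian and each operator $a\mapsto gag^{-1}$, $g\in\Gamma$, is locally finite with eigenvalues in $\Theta$.

The objects of $\cP_\Lambda$ are the pointed commutative Poisson Hopf algebras $P$ such that $\Gamma=G(P)$ is finitely generated, $\{\Gamma,\Gamma\}=0$, and each operator $D_g=g^{-1}\{g,-\}$, $g\in\Gamma$, is locally finite with eigenvalues in $\Lambda$.

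The main result, Theorem \ref{te:main}, is that \emph{$\cH_\Lambda$ and $\cP_\Lambda$ are equivalent}. The equivalence does not change the underlying vector space or the coradical filtration. The category $\cH_\Lambda$ contains all connected Hopf algebras, and for suitable $\Lambda$ it contains the quantized enveloping algebras at a parameter that is not a root of unity. It is closed under lifting, and it imposes no condition on generators or growth.

The first section recalls the nerves of \cite{PS}, on which our approach rests. The formal theory does not apply to numerical parameters, for two reasons. First, a braid group representation need not be the monodromy of a Knizhnik--Zamolodchikov connection with prescribed exponents. In the second section we show that those which are form a class closed under subquotients and extensions, by a degree argument familiar from Hilbert's twenty-first problem. In the third section we use this to transport lax monoidal functors in both directions.

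Second, the map that has to be inverted in order to define the new comultiplication is no longer the identity modulo $\hbar$. In the fourth section we prove that it is invertible for free pointed Hopf algebras. In the last section we reach the general case by degenerations, of the kind used in \cite{AS1} and \cite{Me}.

We then give the applications. The Gelfand--Kirillov dimension is preserved (Theorem \ref{te:GK}), so the objects of $\cH_\Lambda$ of finite Gelfand--Kirillov dimension are classified by Poisson algebraic groups (Corollary \ref{co:class}). Solvable Poisson groups whose characters Poisson commute have non-formal quantizations (Corollary \ref{co:quant}). The theory of pointed Hopf algebras with parameter $q$ is the same for all $q$ that are not roots of unity (Corollary \ref{co:q}). The connected case, Corollary \ref{co:conn}, may be expected by specialists in quantization, since there the formal series terminate; we do not know a reference for it. We obtain no result for non-abelian groups, or when $\Theta$ has torsion.\medskip

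\textbf{Notation.} The base field is $\C$ unless another one is named. The groups $\Lambda$ and $\Theta$ are fixed as above. We write $[n]=\{1,\dots,n\}$, and $PB_n$ is the pure braid group. We use Sweedler's notation without summation signs. A Poisson Hopf algebra is a commutative Hopf algebra with a Poisson bracket for which $\Delta$ is a Poisson map. For general facts on Hopf algebras we refer to \cite{Mo}.

\section{Nerves of Hopf algebras and of Poisson Hopf algebras}

In this section we recall how a Hopf algebra is encoded by a lax monoidal functor. We then decompose this functor in the graded case.

\begin{claim}\label{cl:B}
Let $\fB$ be the strict braided monoidal category freely generated by a commutative algebra. Its objects are the integers $n\geq0$, with addition as tensor product. The generating algebra is the object $1$, with multiplication $m$, unit $\eta$ and braiding $c$.

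Every morphism $\varphi:n\to k$ lies over a map $f:[n]\to[k]$. It can be written as $\varphi=\nu\beta$, where $\beta$ is a braid and $\nu$ is a tensor product of iterated multiplications and units. By commutativity, $\nu\gamma=\nu$ whenever the braid $\gamma$ involves only the strands in one fibre of $\nu$. Hence the morphisms over $f$ form one orbit under right multiplication by $PB_n$.
\end{claim}

\begin{claim}\label{cl:I}
Let $\ft_n$ be the Lie algebra generated by $t_{ij}=t_{ji}$, for $i\neq j$ in $[n]$, with relations $[t_{ij},t_{kl}]=0$ and $[t_{ij},t_{ik}+t_{jk}]=0$ for distinct indices. For $I\subseteq[n]$ let $t_I$ be the sum of the $t_{ij}$ with $i<j$ in $I$. The elements $t_I$ and $t_J$ commute if $I$ and $J$ are nested or disjoint. For disjoint subsets put $t_{I,J}=t_{I\cup J}-t_I-t_J$.

A map $f:[n]\to[k]$ gives a homomorphism $f^*:\ft_k\to\ft_n$, with $f^*t_{ab}=t_{f^{-1}(a),f^{-1}(b)}$. Let $\mathfrak a_f$ be the span of the $t_{ij}$ with $f(i)=f(j)$. We define a linear category $\fI$, with objects $n\ge0$, by
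\[
\fI(n,k)=\bigoplus_{f:[n]\to[k]}U(\ft_n)/\mathfrak a_fU(\ft_n).
\]
The class of $x$ in the summand $f$ is written $fx$, and composition is given by $(gy)(fx)=(gf)(f^*(y)x)$. Disjoint union makes $\fI$ a symmetric monoidal category, whose symmetry we also call $c$. It has an infinitesimal braiding $t^{n,k}=t_{[n],[n+k]\setminus[n]}$. The object $1$ is a commutative algebra with $mt_{12}=0$, and $\fI$ is freely generated by such an algebra.
\end{claim}

\begin{definitions}
a) A \emph{braided functor} is a braided lax monoidal functor $F$ from $\fB$ to vector spaces. Its monoidal structure is denoted by $\mu:F(n)\ot F(k)\to F(n+k)$.

b) An \emph{infinitesimal functor} is a linear symmetric lax monoidal functor from $\fI$ to vector spaces such that $t^{n,k}\mu=0$.

c) For a functor $F$ of either kind and $n\geq2$, the \emph{Segal map} is
\[
\sigma_n=F(1\ot m^{\ot(n-2)}\ot1)\,\mu:\ F(2)^{\ot(n-1)}\longrightarrow F(n).
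\]
We call $F$ a \emph{nerve} if all the $\sigma_n$ and the unit maps $\C\to F(0)\to F(1)$ are bijective.
\end{definitions}

If $F$ is a nerve, then $F(2)$ has the comultiplication $\sigma_3^{-1}F(1\ot\eta\ot1)$, the counit $F(m)$, and the product $F((m\ot m)(1\ot c\ot1))\mu$. In the infinitesimal case it also has the bracket $F((m\ot m)(1\ot c\ot 1)t_{23})\mu$.

\begin{claim}\label{cl:N}
Let $A$ be a Hopf algebra with bijective antipode. With the coaction $\Delta$ and the adjoint action, $A$ is a commutative algebra in ${}^A_A\mathcal{YD}$. The braiding is
\[
c(x\ot y)=x_{(1)}yS(x_{(2)})\ot x_{(3)}.
\]
Taking left coinvariants, we get a braided functor $N(A)(n)=(A^{\ot n})^{co}$.

Let $P$ be a Poisson Hopf algebra. The dressing action $x\triangleright y=\{x_{(1)},y\}S(x_{(2)})$ extends to tensor powers by the Leibniz rule. With this action and the coaction $\Delta$, $P$ is a commutative algebra in the infinitesimal counterpart of the Yetter--Drinfeld category. There the infinitesimal braiding is the comodule map
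\begin{equation}\label{eq:t}
t(v\ot w)=v_{(0)}\ot v_{(-1)}\triangleright w+w_{(-1)}\triangleright v\ot w_{(0)}.
\end{equation}
We have $mt=0$ on $P\ot P$, and $t$ vanishes on tensor products of coinvariants. Thus $N(P)(n)=(P^{\ot n})^{co}$ is an infinitesimal functor.

Let $B$ be either $A$ or $P$. The map $\mathrm{id}^{\ot n}\ot\varepsilon$ identifies $N(B)(n+1)$ with $B^{\ot n}$, compatibly with the braids, or the $t_{ij}$, on the first $n$ strands. We identify $B$ with $N(B)(2)$ by $a\mapsto S(a_{(1)})\ot a_{(2)}$. Then $N(B)$ is a nerve, and the operations on $N(B)(2)$ are those of $B$.
\end{claim}

\begin{theorem}[Pulmann and \v{S}evera \cite{PS}]\label{te:PS}
Over a field of characteristic zero, $F\mapsto F(2)$ is an equivalence from braided functors that are nerves to Hopf algebras with bijective antipode. It is also an equivalence from infinitesimal functors that are nerves to Poisson Hopf algebras.
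\end{theorem}

By (\ref{cl:N}), the inverse equivalence is $N$ in both cases.

\begin{claim}\label{cl:blocks}
Let $B$ be a graded Hopf algebra or a graded Poisson Hopf algebra. The grading may be by $\mathbb N$ or by $\mathbb N^J$. Assume that $B(0)=\C\Gamma$ with $\Gamma$ abelian, and that the bracket is zero on $B(0)$. Let $p:B\to B(0)$ be the projection, and put
\[
R=\{b\in B\mid b_{(1)}\ot p(b_{(2)})=b\ot1\}.
\]
Then $B=\bigoplus_{g\in\Gamma}Rg$. Each $Rg$ is a left coideal. Since $\C\Gamma$ is commutative and has zero bracket, $Rg$ is stable under the adjoint or the dressing action.

The \emph{block} of $N(B)(n)$ with degree $\alpha$ and \emph{labels} $(g_1,\dots,g_n)$ is the space of coinvariants of degree $\alpha$ in $Rg_1\ot\cdots\ot Rg_n$. The space $N(B)(n)$ is the direct sum of its blocks, and each block is stable under $PB_n$ or $\ft_n$. A morphism over $f$ preserves degrees and multiplies the labels along the fibres of $f$. The map $\mu$ adds degrees and concatenates labels. If $a\in Rg$ and $p(a_{(1)})\ot a_{(2)}=h\ot a$, then $a\in N(B)(2)$ has labels $(h^{-1},g)$.

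It follows that the inverse image of a block under $\sigma_n$ is a sum of tensor products of blocks. We call it the corresponding \emph{source block}. If the homogeneous components of $R$ are finite-dimensional, then so are all blocks.
\end{claim}

\section{Monodromy of admissible modules}

In this section we compare representations of $\ft_n$ with representations of $PB_n$. The condition $\Lambda\cap\Z=0$ is used twice: it excludes resonances, and it forces certain degrees to vanish.

\begin{definitions}
a) A $\ft_n$-module is \emph{admissible} if it is a union of finite-dimensional submodules on which all the $t_I$ have their eigenvalues in $\Lambda$.

b) We denote by $\hU_n$ the inverse limit of the finite-dimensional quotient algebras of $U(\ft_n)$ that are admissible modules. Admissible modules are the same as discrete $\hU_n$-modules.

c) Let $X$ be the space of $n$ distinct ordered points in $\C$. The monodromy of the flat connection
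\begin{equation}\label{eq:KZ}
\nabla=d-\sum_{i<j}t_{ij}\,d\log(z_i-z_j)
\end{equation}
on $X$ defines a homomorphism $\rho:PB_n\to\hU_n^\times$. A $PB_n$-module is \emph{admissible} if it is obtained from an admissible $\ft_n$-module through $\rho$.
\end{definitions}

\begin{proposition}\label{pr:RH}
a) The span of $\rho(PB_n)$ is dense in $\hU_n$. Consequently, for admissible $\ft_n$-modules, every $PB_n$-submodule is a $\ft_n$-submodule and every $PB_n$-linear map is $\ft_n$-linear.

b) Admissible modules, over $\ft_n$ or over $PB_n$, are closed under submodules, quotients, directed unions and extensions.
\end{proposition}

\begin{proof}
Choose a smooth projective variety $\overline X\supset X$ whose boundary $Y$ is a normal crossing divisor. As $\overline X$ is rational, $H^1(\overline X,\mathcal O)=0$. The space $H^0(\overline X,\Omega^1(\log Y))$ embeds in $H^1(X,\C)$ by \cite{De2}, so it is spanned by the forms $d\log(z_i-z_j)$.

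Choose a set of representatives of $\C/\Z$ containing $\Lambda$. By \cite[II.5.4]{De1}, every local system on $X$ has a unique extension to a vector bundle on $\overline X$ with a logarithmic connection whose residues have eigenvalues in this set. This extension is an exact functor.

Let $V$ be a finite-dimensional admissible $\ft_n$-module. We claim that the extension of its local system is $V\ot\mathcal O$. Let $v_{ij}$ be the order of $z_i-z_j$ along a component of $Y$, and let $v_0$ be the least of these numbers. For each integer $k$, the condition $v_{ij}\geq k$ defines an equivalence relation on $[n]$. Therefore
\[
\sum_{i<j}v_{ij}t_{ij}=v_0t_{[n]}+\sum_{k>v_0}\ \sum_{I}t_I,
\]
where $I$ runs over the classes of the $k$-th relation. These $t_I$ commute with each other. So the residue of $\nabla$ has its eigenvalues in $\Lambda$, and the claim follows.

a) Let $V'$ be a $PB_n$-submodule of $V$. It extends to a subbundle $\mathcal V'$ of $V\ot\mathcal O$ that is stable under $\nabla$. Restrict $\det\mathcal V'$ to a general complete intersection curve. Its degree is minus the sum of its residues, so it lies in $\Lambda\cap\Z=0$. Hence the map from $\overline X$ to the Grassmannian defined by $\mathcal V'$ is constant. This means that $V'$ is a $\ft_n$-submodule.

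Now take for $V$ an admissible finite-dimensional quotient algebra of $U(\ft_n)$, and for $V'$ the span of $\rho(PB_n)$. Then $V'$ is a left ideal containing $1$, so $V'=V$. This proves density.

b) By (a), only extensions need an argument. The algebras $U(\ft_n)$ and $\C PB_n$ are finitely generated. So a submodule of finite codimension in a finitely generated module is finitely generated, and an extension of locally finite modules is locally finite. We may therefore assume that the extension is finite-dimensional. For $\ft_n$ the assertion is then clear.

Let $L$ be an extension of two finite-dimensional admissible $PB_n$-modules $V_1$ and $V_2$. The corresponding bundle on $\overline X$ is an extension of trivial bundles. It is trivial because $H^1(\overline X,\mathcal O)=0$. Its connection then has the form (\ref{eq:KZ}) with constant matrices $t_{ij}$, and flatness gives the relations of $\ft_n$. Maps between trivial bundles are constant. So the resulting $\ft_n$-module is an extension of $V_1$ and $V_2$, and it is admissible.
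\end{proof}

\section{Braided and infinitesimal functors}

A braided or infinitesimal functor $F$ will be called \emph{admissible} if every $F(n)$ is admissible. We shall prove that the two kinds of admissible functors form equivalent categories.

\begin{claim}
For a map $f:[n]\to[k]$ and a subset $I\subseteq[k]$ we have
\[
f^*t_I=t_{f^{-1}(I)}-\sum_{a\in I}t_{f^{-1}(a)},
\]
and the terms on the right commute. So restriction along $f^*$ preserves admissible modules, and $f^*$ extends to a continuous map $\hU_k\to\hU_n$. The same holds for the embedding $j_I:\ft_{|I|}\to\ft_n$ attached to an ordered subset $I$ of $[n]$.

Replacing $U(\ft_n)$ by $\hU_n$ in (\ref{cl:I}), we get a category $\hI$. The right ideals $\mathfrak a_f\hU_n$ are finitely generated, hence closed. Composition and tensor product in $\hI$ are continuous in each variable. Admissible linear functors on $\fI$ are the same as continuous linear functors from $\hI$ to discrete vector spaces.
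\end{claim}

\begin{claim}\label{cl:Phi}
Let $\Phi(x,y)$ be Drinfeld's associator \cite{Dr}. It is the ratio of the solutions of
\[
G'(z)=\Big(\frac xz+\frac y{z-1}\Big)G(z)
\]
that are normalized at $0$ and at $1$. If $x,y$ lie in a finite-dimensional algebra, then $\Phi(sx,sy)$ is a meromorphic function of $s\in\C$, equal to $1$ at $s=0$. It is regular and invertible at $s$ unless $\mathrm{ad}(sx)$ or $\mathrm{ad}(sy)$ has a non-zero integer eigenvalue. It acts as the identity on every vector or linear form that is killed by $x$ and $y$.

Drinfeld proves that the associativity constraint $\Phi(st^{n,k},st^{k,l})$ and the braiding $c\exp(\pi ist^{n,k})$ satisfy the pentagon and hexagon axioms as power series in $s$. On each finite-dimensional module these axioms are thus identities between meromorphic functions. On admissible modules the functions are regular at $s=1$, because $\Lambda\cap\Z=0$. Putting $s=1$, we obtain a new braided monoidal structure on $\hI$, which we denote by $\hI^\Phi$.

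The object $1$ is still a commutative algebra in $\hI^\Phi$, since iterated multiplications kill all the $t_{ij}$. So there is a braided strong monoidal functor
\[
\mathsf Z:\fB\longrightarrow\hI^\Phi
\]
that sends $n$ to the $n$-th tensor power of $1$, bracketed from the left. If $\varphi$ lies over $f$, then $\mathsf Z(\varphi)=fu_\varphi$, where $u_\varphi\in\hU_n^\times$ is a product of associators and exponentials. The monoidal constraints of $\mathsf Z$ are also such products.

By the construction of $\Phi$, the restriction of $\mathsf Z$ to $PB_n$ is the monodromy of (\ref{eq:KZ}), computed on the solution that is normalized in the asymptotic zone of this bracketing. That solution exists because no resonance occurs. So the restriction is conjugate to $\rho$ in $\hU_n$, and from now on we take it as $\rho$.
\end{claim}

\begin{theorem}\label{te:transport}
The assignment $Q(E)=E\circ\mathsf Z$ is an equivalence from admissible infinitesimal functors to admissible braided functors. It changes neither the spaces $E(n)$ nor the morphisms of functors. Each structure map of $E$ or $Q(E)$ is a composite of structure maps of the other one and elements of the algebras $\hU_n$.
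\end{theorem}

\begin{proof}
Let $E$ be a continuous functor on $\hI$, with natural maps $\mu$ and a unit. We first show that $E$ is an infinitesimal functor if and only if it is braided lax monoidal on $\hI^\Phi$.

Assume either condition. We claim that the operators $t^{n,k}$ between the factors kill the image of $\mu$, and the images of its twofold iterates. Under the first condition this follows from naturality and associativity. Under the second one, the pure braids of the two or three factors act trivially on these images, because the category of vector spaces is symmetric. The claim then follows from Proposition \ref{pr:RH}(a). So the constraints of $\hI$ and $\hI^\Phi$ agree on these images, and the two conditions are equivalent. In particular $Q$ is well defined.

Now let $F$ be an admissible braided functor. By Proposition \ref{pr:RH}(a), each $F(n)$ has a unique structure of discrete $\hU_n$-module that extends the action of $PB_n$. For every map $f:[n]\to[k]$ choose a morphism $\varphi=\nu\beta$ over $f$, as in (\ref{cl:B}). We want to define
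\begin{equation}\label{eq:E}
E(fx)=F(\varphi)\,u_\varphi^{-1}x,\qquad x\in\hU_n.
\end{equation}
We have to check that $F(\varphi)u_\varphi^{-1}$ kills $\mathfrak a_fF(n)$.

Write $\mathsf Z(\beta)=wu_\beta$, where $w$ is a permutation. Let $u_\nu$ be the change from the left bracketing to a bracketing in which each fibre of $\nu$ is grouped together and bracketed from the left. We can take $u_\varphi=w^*(u_\nu)u_\beta$. Let $I$ be a fibre of $f$, ordered by means of $w$. Let $\gamma\in PB_{|I|}$, and let $\widetilde\gamma\in PB_n$ be the same braid placed on the corresponding fibre of $\nu$. Then
\[
\varphi\,\beta^{-1}\widetilde\gamma\beta=\varphi
\qquad\text{and}\qquad
\rho(\beta^{-1}\widetilde\gamma\beta)=u_\varphi^{-1}\,j_I(\rho(\gamma))\,u_\varphi .
\]
Hence $F(\varphi)u_\varphi^{-1}j_I(\rho(\gamma))=F(\varphi)u_\varphi^{-1}$. By density in $\hU_{|I|}$, the map $F(\varphi)u_\varphi^{-1}$ kills the image of $t_{ij}$ for all $i,j\in I$, as required.

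Thus (\ref{eq:E}) defines $E$ on all morphisms of $\hI$, and for each vector $v$ the map $\xi\mapsto E(\xi)v$ is continuous. Every morphism of $\fB$ over $f$ is $\varphi$ composed with a pure braid, so $E\circ\mathsf Z=F$. Moreover the span of $\mathsf Z(\fB(n,k))$ is dense in $\hI(n,k)$, by Proposition \ref{pr:RH}(a).

The identity $E(\xi'\xi)=E(\xi')E(\xi)$ holds on these dense subspaces. By continuity it extends first in $\xi$ and then in $\xi'$. So $E$ is a functor. We define its maps $\mu$ from those of $F$, by removing the monoidal constraints of $\mathsf Z$. They are natural by the same density argument. They are associative, unital and braided on $\hI^\Phi$, because those of $F$ are so on $\fB$. By the first part of the proof, $E$ is an infinitesimal functor, and $Q(E)=F$.

Density also shows that $Q$ is fully faithful. The last assertion follows from (\ref{eq:E}).
\end{proof}

\begin{claim}\label{cl:conseq}
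We record some consequences. The functors $E$ and $Q(E)$ have the same subfunctors closed under $\mu$. They have the same gradings and filtrations compatible with $\mu$, and $Q$ commutes with passing to the associated graded functor. If one of them is a nerve $N(B)$ as in (\ref{cl:blocks}), then the structure maps of the other one obey the same rules for degrees and labels, since $\hU_n$ preserves blocks.
\end{claim}

\begin{claim}\label{cl:M}
Let $\cM$ be the field of meromorphic functions of $s\in\C$. Let $E$ be an infinitesimal functor for which all the $\ft_n$-modules $E(n)$ are locally finite. If we keep the parameter $s$ in (\ref{cl:Phi}), we obtain a braided functor $E_\cM$ over $\cM$, with $E_\cM(n)=E(n)\ot\cM$. Its structure maps are regular at $s=0$, where they are those of $E$. If $E$ is admissible they are also regular at $s=1$, where they are those of $Q(E)$.
\end{claim}

\section{Free pointed Hopf algebras}

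It is not clear from Theorem \ref{te:transport} that $Q$ takes nerves to nerves. In this section we prove it for free objects.

\begin{claim}\label{cl:free}
Let $\Gamma$ be a finitely generated abelian group and let $W=\bigoplus_{K\in\Gamma}W_K$ be a $\Gamma$-graded vector space.

If $\Gamma$ acts on each $W_K$, we put $A(W)=T(W)\#\C\Gamma$.

Suppose instead that we are given commuting operators $D_g$ on each $W_K$, additive in $g\in\Gamma$. We then put $P(W)=\mathrm{Sym}(L(W))\ot\C\Gamma$, where $L(W)$ is the free Lie algebra on $W$. We extend the $D_g$ to Poisson derivations of $\mathrm{Sym}(L(W))$, and we set $\{\Gamma,\Gamma\}=0$ and $\{g,x\}=gD_g(x)$. Thus $P(W)$ is the Poisson algebra freely generated by $\C\Gamma$ and $W$ subject to these relations.

In both cases the formulas
\[
\Delta(g)=g\ot g,\qquad \Delta(w)=w\ot1+K\ot w\quad(g\in\Gamma,\ w\in W_K)
\]
respect the defining relations. They make $A(W)$ a graded Hopf algebra and $P(W)$ a graded Poisson Hopf algebra. The space $R$ of (\ref{cl:blocks}) is $T(W)$ in the first case and $\mathrm{Sym}(L(W))$ in the second one.

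For the rest of this section $W$ is \emph{diagonal}. This means that it has a finite basis $(w_j)_{j\in J}$ with $w_j\in W_{K_j}$, and that there are homomorphisms $b_j:\Gamma\to\Lambda$ such that
\[
gw_jg^{-1}=e^{2\pi ib_j(g)}w_j\ \text{ in }A(W),\qquad D_g(w_j)=b_j(g)w_j\ \text{ in }P(W).
\]
Both algebras are then graded by $\mathbb N^J$, with $w_j$ of degree $e_j$. By the Poincar\'e--Birkhoff--Witt theorem, $T(W)$ and $\mathrm{Sym}(L(W))$ have the same Hilbert series. Hence corresponding blocks of $N(A(W))$ and $N(P(W))$ have the same finite dimension.
\end{claim}

\begin{lemma}\label{le:adm}
The functor $E=N(P(W))$ is admissible.
\end{lemma}

\begin{proof}
Write $P=P(W)$. The blocks are finite-dimensional, so we only have to compute eigenvalues.

The central elements $t_{[n]}$ commute with all morphisms of $\fI$. They also satisfy $t_{[n+k]}\mu=\mu(t_{[n]}\ot1+1\ot t_{[k]})$. Hence the operator $\tau=t_{12}$ on $E(2)=P$ is a derivation of the product and of the bracket. Moreover $\sigma_n$ identifies $t_{[n]}$ with the sum of the copies of $\tau$ on $P^{\ot(n-1)}$.

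By (\ref{eq:t}) we have $\tau(a)=S(a_{(1)})\triangleright a_{(2)}$. So $\tau(g)=0$ and $\tau(w_j)=-b_j(K_j)w_j$. Therefore $t_{[n]}$ acts on the part of degree $\alpha$ of $E(n)$ by the scalar $-\sum_j\alpha_jb_j(K_j)$.

For a general subset $I$ we may assume by symmetry that $I=[k]$. It suffices to find the eigenvalues $\lambda$ of $t_{[k]}$ on $P^{\ot k}$. This operator is a comodule map, and it preserves degrees and the summands $Rg_1\ot\cdots\ot Rg_k$. In the eigenspace of $\lambda$ choose a vector $v\ne0$ of least total degree, lying in one such summand and homogeneous of some degree $\alpha$. By minimality, the coaction sends $v$ to $g\ot v$ for some $g\in\Gamma$. Thus $v\ot g^{-1}\in E(k+1)$.

On this vector $t^{k,1}$ acts by $-\sum_j\alpha_jb_j(g)$, in view of (\ref{eq:t}). Since $t_{[k+1]}=t_{[k]}+t^{k,1}$, we get
\[
\lambda=\sum_j\alpha_j\big(b_j(g)-b_j(K_j)\big)\in\Lambda.\qedhere
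\]
\end{proof}

\begin{proposition}\label{pr:free}
For diagonal $W$ there is an isomorphism of braided functors $N(A(W))\simeq Q(N(P(W)))$.
\end{proposition}

\begin{proof}
Let $E=N(P(W))$, and consider the functor $E_\cM$ of (\ref{cl:M}). Its Segal maps send each source block to the corresponding block by a square matrix that is invertible at $s=0$. So $E_\cM$ is a nerve. By Theorem \ref{te:PS}, $H=E_\cM(2)$ is a graded Hopf algebra over $\cM$. We denote its product by $*$.

In degree zero all the $t_{ij}$ vanish, so $H(0)=\cM\Gamma$. The rules for labels show that $g*w_j$ and $w_j*g$ are multiples of $w_jg$. They are non-zero, as one sees at $s=0$. Hence
\[
g*w_j=\chi_j(g)\,w_j*g
\]
for a character $\chi_j:\Gamma\to\cM^\times$. The same rules show that $\Delta(w_j)$ is a combination of $w_j\ot1$ and $K_j\ot w_j$. By the counit axiom, both coefficients are $1$.

Let $A_\cM=T(W)\#\cM\Gamma$ be the Hopf algebra defined by the $K_j$ and the $\chi_j$. We have obtained a Hopf algebra map $A_\cM\to H$, and hence a morphism of braided functors
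\[
\iota:N(A_\cM)\longrightarrow E_\cM .
\]
It sends $\sigma_n$ of a tensor product of monomials to $\sigma_n$ of the tensor product of the corresponding $*$-monomials. It preserves blocks, and it is bijective in the degrees $e_j$.

To compute $\chi_j$, take the block of degree $e_j$ with labels $(g,1,(K_jg)^{-1})$. By (\ref{cl:N}) it is identified on both sides with the span of $w_jg\ot1$ and $g\ot w_j$. In $A_\cM\ot A_\cM$ the operator $c^2$ fixes $w_jg\ot1$, and modulo this vector it multiplies $g\ot w_j$ by $\chi_j(g)$. In $P(W)\ot P(W)$ the operator $t$ kills $w_jg\ot1$, and modulo this vector it multiplies $g\ot w_j$ by $b_j(g)$. On $E_\cM(3)$ the square of the braiding of the first two strands is $\exp(2\pi ist_{12})$. Comparing determinants, we find
\[
\chi_j(g)=e^{2\pi isb_j(g)}.
\]

In the bases given by monomials and Segal maps, the structure maps of $N(A_\cM)$ therefore have entire coefficients. At $s=1$ they become those of $N(A(W))$. By Lemma \ref{le:adm} the structure maps of $E_\cM$ are regular at $s=1$, and so is $\iota$, by its description above. We get a morphism of braided functors
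\[
\iota_1:N(A(W))\longrightarrow Q(E).
\]

The image of $\iota_1$ is a subfunctor of $Q(E)$ closed under $\mu$. By (\ref{cl:conseq}) it is also such a subfunctor of $E$. Its value at $2$ is then closed under the product and the bracket of $P(W)$, and it contains $\Gamma$ and $W$. So this value is $E(2)$. Since the Segal maps of $E$ are onto, $\iota_1$ is surjective. Corresponding blocks have the same finite dimension, so $\iota_1$ is bijective.
\end{proof}

\section{Main results and applications}

We now deduce the general case from Proposition \ref{pr:free}. The argument is the same for Hopf algebras and for Poisson Hopf algebras, so we treat them together. In the Poisson case, subobjects, quotients, gradings and filtrations are required to respect the bracket. Recall that a pointed Hopf algebra has a bijective antipode.

\begin{definition}
An object $B$ of $\cH_\Lambda$ or $\cP_\Lambda$ is \emph{good} if $N(B)$ is admissible and corresponds, under Theorem \ref{te:transport}, to the nerve of an object $B'$ of the other category.
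\end{definition}

In that case $B$ and $B'$ have the same underlying vector space, and $B'$ is good with $B''=B$. The group algebra of a finitely generated abelian group is good and corresponds to itself with the zero bracket, since pure braids act trivially on its nerve. By Proposition \ref{pr:free}, $A(W)$ and $P(W)$ are good when $W$ is diagonal.

\begin{lemma}\label{le:good}
Let $B$ be an object of $\cH_\Lambda$ or $\cP_\Lambda$, and let $\Gamma=G(B)$.

a) Suppose that $B$ is good and graded, that $B(0)=\C\Gamma$, and that $R$ has finite-dimensional components. Then every graded quotient $C$ of $B$ with $C(0)=\C\Gamma$ is good.

b) A directed union of good subobjects containing $\Gamma$ is good.

c) Suppose that $B$ has a filtration, compatible with all the operations, of one of the following kinds:

\quad\textup{(i)} it is increasing and exhaustive, and starts with $B_0=\C\Gamma$;

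\quad\textup{(ii)} $B$ is graded with $B(0)=\C\Gamma$, and the filtration is homogeneous, finite in each degree and trivial in degree zero.

\noindent If $\gr B$ is good, then so is $B$. The filtration is then compatible with the operations of $B'$, and $\gr(B')=(\gr B)'$.
\end{lemma}

\begin{proof}
a) The maps $N(B)(n)\to N(C)(n)$ are surjective, so $N(C)$ is admissible by Proposition \ref{pr:RH}. The Segal maps of the transported functor are surjective, because those for $B$ are so. By (\ref{cl:conseq}) they send each source block of $N(C)$ to the corresponding block. These two spaces have the same finite dimension, so the maps are bijective. The resulting algebra $C'$ is a quotient of $B'$, hence it belongs to the same category as $B'$.

b) Nerves, their Segal maps and the transport all commute with directed unions.

c) Filter $N(B)(n)\simeq B^{\ot(n-1)}$ by the tensor product filtration. All its structure maps are expressed by the operations of $B$. So they are filtered, and $\gr N(B)=N(\gr B)$. By Proposition \ref{pr:RH}(b), $N(B)$ is admissible.

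By (\ref{cl:conseq}) the Segal maps of the transported functor are filtered, and their associated graded maps are those for $\gr B$. Hence they are filtered isomorphisms. Theorem \ref{te:PS} now gives a filtered algebra $B'$ with $\gr(B')=(\gr B)'$.

The part of degree zero of $B'$, for the filtration in case (i) and for the grading in case (ii), is $(\C\Gamma)'=\C\Gamma$. So $B'$ is pointed with group $\Gamma$, and its group-like elements commute or Poisson commute. Conjugation by $g$, or the operator $D_g$, preserves the filtration of $B'$. It is locally finite on $\gr(B')$ with eigenvalues in $\Theta$, respectively $\Lambda$. So it has the same properties on $B'$.
\end{proof}

\begin{theorem}\label{te:main}
There is an equivalence of categories
\[
\cQ:\cP_\Lambda\longrightarrow\cH_\Lambda
\]
that is the identity on underlying vector spaces and linear maps. For every $P$ in $\cP_\Lambda$ the following assertions hold.

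a) $P$ and $\cQ(P)$ have the same group of group-like elements and the same coradical filtration. Moreover $\gr\cQ(P)=\cQ(\gr P)$.

b) The Hopf subalgebras and the Hopf ideals of $\cQ(P)$ are exactly the Poisson Hopf subalgebras and the Poisson Hopf ideals of $P$.
\end{theorem}

\begin{proof}
By Theorems \ref{te:PS} and \ref{te:transport}, the equivalence exists as soon as every object $B$ of the two categories is good. We prove this in three steps.

\emph{Step 1.} The coradical filtration of $B$ is of kind (i). For the Hopf algebra operations this is \cite[Lemma 5.2.8]{Mo}. For the bracket, recall that $x\in B_i$ if and only if every iterated coproduct of $x$ is a sum of tensors with at most $i$ factors outside $B_0$. The iterated coproducts are Poisson maps and $B_0$ is a Poisson subalgebra, so $\{B_i,B_j\}\subseteq B_{i+j}$. By Lemma \ref{le:good}(c) we may assume that $B$ is graded, with $B(0)=\C\Gamma$.

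\emph{Step 2.} Let $I=\bigoplus_{d>0}B(d)$. Let $(I^{[k]})_{k\geq0}$ be the smallest decreasing filtration with $I^{[0]}=B$ and $I^{[1]}=I$ that is compatible with the product, and with the bracket if there is one. It is compatible with $\Delta$ and $S$, because $\Delta(I)\subseteq I\ot B+B\ot I$ and $S(I)\subseteq I$. It is of kind (ii), because $I^{[k]}$ lies in degrees at least $k$.

The associated graded object is generated, as an algebra or as a Poisson algebra, by its components of degrees $0$ and $1$. So we may assume that $B$ itself has this property. Then $B(1)=W\ot\C\Gamma$, where $W=R(1)$ is spanned by skew-primitive elements, and $B$ is a graded quotient of $A(W)$ or $P(W)$.

The group $\Gamma$ is finitely generated, and its elements give commuting locally finite operators on $W$. Hence $W$ is a directed union of finite-dimensional stable $\Gamma$-graded subspaces. By Lemma \ref{le:good}(a) and (b), it suffices to treat $A(W)$ and $P(W)$ with $W$ finite-dimensional.

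\emph{Step 3.} Choose a complete flag of stable $\Gamma$-graded subspaces of $W$. It induces a filtration of kind (ii) on $A(W)$ or $P(W)$, whose associated graded object is $A(\gr W)$ or $P(\gr W)$. The eigenvalues on $\gr W$ are homomorphisms from $\Gamma$ to $\Theta\simeq\Lambda$, respectively to $\Lambda$. So $\gr W$ is diagonal, and we conclude by Proposition \ref{pr:free} and Lemma \ref{le:good}(c).

Thus every object is good, and we put $\cQ(P)=P'$.

a) By Lemma \ref{le:good}(c), the coradical filtration of $B$ is a coalgebra filtration of $B'$ that starts with the coradical of $B'$. So it is contained, term by term, in the coradical filtration of $B'$. By symmetry the two filtrations are equal. The formula for $\gr$ is part of the same lemma.

b) Both categories are closed under subobjects and quotients, and $\cQ$ does not change linear maps.
\end{proof}

In particular, the liftings of a coradically graded Hopf algebra $\cQ(P)$ correspond to the objects of $\cP_\Lambda$ whose associated graded object is $P$. Also, $\cQ(P)$ is generated by group-like and skew-primitive elements if and only if $P$ is so generated as a Poisson algebra.

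\begin{theorem}\label{te:GK}
Let $A=\cQ(P)$. Then $\GK A=\GK\gr A=\GK P$. If this number is finite, then $A$, $\gr A$ and $P$ are finitely generated algebras.
\end{theorem}

\begin{proof}
Let $B$ be a graded object with $B(0)=\C\Gamma$. The subspace $R$ is the sum of the blocks of $N(B)(2)$ with second label $1$. By (\ref{cl:conseq}) it is the same for $B$ and for $B'$. On the Poisson side the algebra $R$ is isomorphic to the quotient by the elements $g-1$, $g\in\Gamma$. This is a connected graded commutative Hopf algebra, hence a polynomial algebra on homogeneous generators \cite{MM}.

We apply this to $\gr A$ and $\gr P$. Write $R_A$ and $R_P$ for the two algebra structures on $R$. Let $d\leq\infty$ be the number of polynomial generators of $R_P$, and let $r$ be the rank of $\Gamma$.

If $R_A$ is finitely generated, then $\GK R_A$ is read off from its Hilbert series, so it equals $d$. In general, every finite subset of $\gr A$ lies in a finite-dimensional graded subcoalgebra stable under conjugation by $\Gamma$. So $\gr A$ is a directed union of graded Hopf subalgebras $R_\lambda\#\C\Gamma$ with $R_\lambda$ finitely generated. By Theorem \ref{te:main}(b) these are also Poisson Hopf subalgebras of $\gr P$, and the previous case applies to each of them. Taking suprema, we get $\GK R_A=d$.

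If $d$ is finite, then the generators of $R_P$ lie in some $R_\lambda$. Hence $R_\lambda=R$, and $R_A$, $\gr A$, $A$ and $P$ are finitely generated.

We always have $\GK A\geq\GK\gr A\geq r+d$. For the opposite inequality assume that $d<\infty$, and let $C$ be a finite-dimensional subcoalgebra of $A$. Let $\Gamma_k$ be the ball of radius $k$ for a word metric on $\Gamma$. Choose $k$ such that $C\subseteq A_k$ and $G(C)\subseteq\Gamma_k$. Then $C^n$ is a subcoalgebra of $A_{kn}$ whose group-like elements lie in $\Gamma_{kn}$. Consequently
\[
\gr(C^n)\subseteq\bigoplus_{g\in\Gamma_{kn}}\ \bigoplus_{l\leq kn}R(l)\,g,
\]
and $\dim C^n=O(n^{r+d})$. Thus $\GK A=r+d$. The same estimates apply to $P$.
\end{proof}

\begin{corollary}\label{co:class}
The isomorphism classes of Hopf algebras in $\cH_\Lambda$ of finite Gelfand--Kirillov dimension $n$ correspond bijectively to the isomorphism classes of affine algebraic Poisson groups $G$ of dimension $n$ with the following properties:

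(a) $G$ is an extension of a diagonalizable group by a unipotent group;

(b) the characters of $G$ Poisson commute;

(c) for every character $g$, the operator $D_g$ on $\mathcal O(G)$ is locally finite with eigenvalues in $\Lambda$.
\end{corollary}

\begin{proof}
A finitely generated commutative Hopf algebra is pointed if and only if its spectrum satisfies (a). Now apply Theorems \ref{te:main} and \ref{te:GK}.
\end{proof}

\begin{corollary}\label{co:conn}
The category of connected Hopf algebras of finite Gelfand--Kirillov dimension is anti-equivalent to the category of finite-dimensional Lie bialgebras whose underlying Lie algebra is nilpotent. The Gelfand--Kirillov dimension corresponds to the dimension.
\end{corollary}

\begin{proof}
When $\Gamma=1$, the group $G$ is unipotent and conditions (b) and (c) are empty. Multiplicative Poisson structures on the simply connected group $G$ correspond to Lie bialgebra structures on its Lie algebra. They are algebraic, because the exponential map is a polynomial isomorphism and the adjoint representation is unipotent.
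\end{proof}

\begin{corollary}\label{co:quant}
Let $G$ be a connected solvable affine algebraic Poisson group whose characters Poisson commute. For all but countably many $s\in\C$, the algebra $\mathcal O(G)$ with the bracket $s\{-,-\}$ belongs to $\cP_\Lambda$ for a suitable $\Lambda$. So it has a quantization, which is a finitely generated pointed Hopf algebra over $\C$ of Gelfand--Kirillov dimension $\dim G$.
\end{corollary}

\begin{proof}
The Hopf algebra $P=\mathcal O(G)$ is pointed, by the Lie--Kolchin theorem. By the proof of Theorem \ref{te:GK}, applied to the zero bracket, the subalgebra $R$ of $\gr P$ is finitely generated. Each $D_g$ preserves the coradical filtration. It induces a graded derivation of $\gr P$ that preserves $R$ and kills $\Gamma$. Hence the $D_g$ are locally finite, with eigenvalues in a finitely generated group $\Lambda_0$. The condition $s\Lambda_0\cap\Z=0$ fails for only countably many $s$.
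\end{proof}

\begin{corollary}\label{co:q}
For $q\in\C^\times$ not a root of unity, let $\cH(q)$ be the category $\cH_\Lambda$ with $\Theta=q^{\Z}$. All the categories $\cH(q)$ are equivalent. The equivalences preserve groups of group-like elements, coradical filtrations, Hopf subalgebras, Hopf ideals and Gelfand--Kirillov dimensions.
\end{corollary}

\begin{proof}
Write $q=e^{2\pi i\lambda}$ and $q'=e^{2\pi i\lambda'}$. Multiplying brackets by $\lambda'/\lambda$ is an isomorphism from $\cP_{\Z\lambda}$ to $\cP_{\Z\lambda'}$.
\end{proof}

\begin{example}\label{ex:Jordan}
Let $P=\C[g^{\pm1},x]$, with $g$ group-like and $\Delta(x)=x\ot1+g\ot x$. For any compatible bracket, $D_g(x)$ is skew-primitive of the same type as $x$. So the compatible brackets are
\[
\{g,x\}=g\big(\lambda x+a(1-g)\big),\qquad\lambda,a\in\C.
\]

If $\lambda\neq0$, we can make $a=0$ by changing $x$. For $\lambda\in\Lambda$, Proposition \ref{pr:free} then shows that $\cQ(P)$ is defined by the relation $gxg^{-1}=e^{2\pi i\lambda}x$.

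If $\lambda=0$ and $a\neq0$, then $\gr P$ has zero bracket, so $\gr\cQ(P)$ is commutative. Hence $\cQ(P)$ is defined by a relation $gxg^{-1}=x+a'(1-g)$. Here $a'\ne0$, since the commutative Hopf algebra corresponds to the zero bracket. This Hopf algebra has no $\C\Gamma$-bilinear projection onto its coradical, because such a projection would take the same value on $x$ and on $gxg^{-1}$. It is therefore not a bosonization in the sense of \cite{AMS}, although it is described by Theorem \ref{te:main}.
\end{example}

\end{document}
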